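\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{TP}{The Trace Problem}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\GL}{GL}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
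\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Infinite Quotients and Traces]{Infinite Quotients and Traces of Tracially Complete $C^\ast$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a type II$_1$ factorial tracially complete $C^\ast$-algebra either has a properly infinite quotient, or it has real rank zero and stable rank one and its projections are classified by traces. In particular, a separable $W^\ast$-bundle of hyperfinite II$_1$ factors is trivial if and only if it has the Dixmier property. We also characterize, by a Hall-type condition on ranks, the algebras for which the \emph{trace problem} has a positive answer. This leads to a $W^\ast$-bundle of hyperfinite II$_1$ factors which has only the expected traces, and yet has a properly infinite quotient.
\end{abstract}

\maketitle

\section{Introduction}

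The trace of a II$_1$ factor classifies its projections, and there is no other trace. Farah and Vaccaro studied in \cite{FV} what remains of these two facts for a continuous family of factors over a compact space $K$. Using Michael's selection theorem, they obtained comparison of projections and a description of all traces for trivial $W^\ast$-bundles with $\dim K\le 1$, and they asked about larger base spaces and non-trivial bundles. Jekel, Ryder and White have since settled the case of all locally trivial bundles \cite{JRW}. In this paper we make no assumption on the bundle or on its base. We find a necessary and sufficient condition for the Murray--von Neumann theory of projections to hold, and another one for the absence of unexpected traces, and we show that the two are not equivalent.

We work in the setting of \cite{CCEGSTW}. A \emph{tracially complete $C^\ast$-algebra} $(\cM,X)$ consists of a unital $C^\ast$-algebra $\cM$ and a non-empty compact convex set $X$ of tracial states (\emph{traces}, for short) such that
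\[
\|a\|_{2,X}\coloneqq\sup_{\tau\in X}\tau(a^*a)^{1/2}
\]
is a norm for which the operator norm unit ball $\cM_1$ is complete. It is \emph{factorial} if $X$ is a face of the set $T(\cM)$ of all traces. It is of \emph{type II$_1$} if the von Neumann algebra $\cM_\tau\coloneqq\pi_\tau(\cM)''$ is of type II$_1$ for all $\tau\in X$. The main examples are Ozawa's $W^\ast$-bundles of II$_1$ factors, and the tracial completions $\overline A^{T(A)}$ of unital $C^\ast$-algebras with traces and without finite-dimensional representations \cite{Ozawa}.

Following \cite{EHSSTW}, we call such an algebra \emph{regular} if it has real rank zero and the following two properties.
\begin{itemize}
\item \emph{Comparison}: if $p,q\in\cM$ are projections and $\tau(p)\le\tau(q)$ for all $\tau\in X$, then $p$ is Murray--von Neumann subequivalent to $q$.
\item \emph{Existence}: every continuous affine function $X\to[0,1]$ has the form $\tau\mapsto\tau(p)$ for a projection $p\in\cM$.
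\end{itemize}
Regularity is known to follow from property $\Gamma$ \cite{CCEGSTW,ET}, from asymptotic freeness \cite{JRW}, and from comparison and divisibility hypotheses \cite{EHSSTW}. For results starting from stable rank one or divisibility of a dense subalgebra, or from real rank zero of the ultrapower, see \cite{Vaccaro,Fu,OpenAI}. On the other hand, Toms showed that regularity can fail \cite{Toms}.

Our first theorem says that there is a single obstruction. By a \emph{properly infinite quotient} we mean a nonzero $C^\ast$-algebra quotient containing two isometries with orthogonal ranges. We write $\cM^\omega$ for the $\|\cdot\|_{2,X}$-ultrapower of $\cM$ along a free ultrafilter $\omega$ on $\bbN$.

\begin{theorem}\label{thm:dichotomy}
For a type II$_1$ factorial tracially complete $C^\ast$-algebra $(\cM,X)$, the following are equivalent.
\begin{enumerate}
\item\label{d:reg} $(\cM,X)$ is regular.
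\item\label{d:sr} $\cM$ has stable rank one.
\item\label{d:ideal} Every proper closed ideal of $\cM$ is annihilated by a trace in $X$.
\item\label{d:quot} $\cM$ has no properly infinite quotient.
\item\label{d:ultra} $\cM^\omega$ has no properly infinite quotient.
\end{enumerate}
If $\cM$ is a $W^\ast$-bundle, these are also equivalent to the following.
\begin{enumerate}[resume]
\item\label{d:dix} $\cM$ has the Dixmier property, that is, the norm-closed convex hull of every unitary orbit meets the center.
\end{enumerate}
\end{theorem}

Neither separability nor amenability is assumed. The substance of the theorem is that \eqref{d:quot} implies \eqref{d:reg}: mere finiteness of the quotients produces projections and compares them. The implication from \eqref{d:reg} to \eqref{d:dix} is \cite[Theorem F]{JRW}.

For amenable algebras, regularity was shown to imply property $\Gamma$ in the course of the proof of the Toms--Winter conjecture in \cite{EHSSTW}. Hence the existence of central sequences can be read off the quotients.

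\begin{corollary}\label{cor:amenable}
\leavevmode
\begin{enumerate}
\item Let $A$ be a unital separable nuclear $C^\ast$-algebra with $T(A)\neq\emptyset$ and no finite-dimensional representations. Then $A$ has uniform property $\Gamma$ if and only if $\overline A^{T(A)}$ has no properly infinite quotient.
\item Let $\cM$ be a $\|\cdot\|_{2,X}$-separable $W^\ast$-bundle all of whose fibers are the hyperfinite II$_1$ factor $\cR$. Then $\cM$ is trivial if and only if it has the Dixmier property, if and only if it has no properly infinite quotient.
\end{enumerate}
\end{corollary}

Condition \eqref{d:ultra} is easy to verify over a finite-dimensional base. This gives the extension of the results of \cite{FV} to non-trivial bundles that is asked for in \cite[\S5]{FV}.

\begin{corollary}\label{cor:findim}
Every $W^\ast$-bundle of II$_1$ factors over a compact Hausdorff space of finite covering dimension is regular, and all its traces are induced by measures on the base.
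\end{corollary}

We turn to the second question.

\begin{TP}[{\cite[Question 1.1]{CCEGSTW}}]
If $(\cM,X)$ is factorial, does every trace on $\cM$ belong to $X$?
\end{TP}

The positive answers in \cite{Evington,FV,ET,EHSSTW,JRW} proceed by constructing and comparing projections of $\cM$. We give an exact criterion which involves only projections in the factors $\cM_\tau$, for $\tau$ in the set $\partial_eX$ of extreme points of $X$. For a finite set $F\subseteq\cM$ and a projection $p\in\cM_\tau$, let $[Fp]\in\cM_\tau$ be the supremum of the range projections of the elements $\pi_\tau(z)p$, for $z\in F$.

\begin{definition}
A positive contraction $e\in\cM$ is \emph{expanding} if there are a finite set $F\subseteq\cM$ and $\lambda>1$ such that
\begin{equation}\label{eq:hall}
\tau([Fp])\ge\lambda\,\tau(p)
\end{equation}
for all $\tau\in\partial_eX$ and all projections $p\in\cM_\tau$ with $p\le\pi_\tau(e)$.
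\end{definition}

\begin{theorem}\label{thm:trace}
For a factorial tracially complete $C^\ast$-algebra $(\cM,X)$, the following are equivalent.
\begin{enumerate}
\item\label{t:trace} $T(\cM)=X$.
\item\label{t:all} Every positive contraction $e\in\cM$ with $\max_{\tau\in X}\tau(e)<1$ is expanding.
\item\label{t:small} There is $\delta>0$ such that every positive contraction $e\in\cM$ with $\max_{\tau\in X}\tau(e)<\delta$ is expanding.
\end{enumerate}
\end{theorem}

Inequality \eqref{eq:hall} is the analogue of the hypothesis of Hall's marriage theorem. It concerns ranks only and contains no lower bound on norms, so it can be arranged by arbitrarily small generic perturbations. We use this to solve the trace problem for a bundle which is not regular.

\begin{theorem}\label{thm:example}
There is a $\|\cdot\|_{2,X}$-separable $W^\ast$-bundle $\cM$ over a compact metrizable space $K$, with all fibers isomorphic to $\cR$, such that
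\begin{enumerate}
\item\label{e:trace} every trace on $\cM$ is induced by a probability measure on $K$,
\item\label{e:scalar} every self-adjoint element of $\cM$ is scalar in at least one fiber.
\end{enumerate}
In particular $\cM$ has no projection of constant trace $1/2$. It is therefore not regular and not trivial, and it has a properly infinite quotient.
\end{theorem}

Item \eqref{e:scalar} gives negative answers to Ozawa's triviality question \cite{Ozawa} and to the question on projections of trace $1/2$ in \cite[\S1.2]{JRW}. The point of the theorem, however, is that \eqref{e:trace} holds at the same time. Even for amenable algebras, the converse of Evington's theorem \cite{Evington} that property $\Gamma$ solves the trace problem is false.

\subsection*{Summary of the paper}
Section \ref{S.2} collects notation and elementary lemmas. Theorem \ref{thm:dichotomy} and its corollaries are proved in Section \ref{S.3}, Theorem \ref{thm:trace} in Section \ref{S.4}, and Theorem \ref{thm:example} in Section \ref{S.5}. We close with some questions in Section \ref{S.6}.

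\section{Preliminaries}\label{S.2}

\subsection{Tracially complete $C^\ast$-algebras}
Let $(\cM,X)$ be tracially complete. We use the same symbol for an element of $\cM$ and its image in $\cM_\tau$. Since $\bigoplus_{\tau\in X}\pi_\tau$ is faithful, equalities and inequalities in $\cM$ can be checked in the algebras $\cM_\tau$. On bounded sets, multiplication and continuous functional calculus are $\|\cdot\|_{2,X}$-continuous. Factoriality will be used in the following form: a positive tracial functional dominated by an element of $X$ is a multiple of an element of $X$.

A \emph{$W^\ast$-bundle} over $K$ is a unital $C^\ast$-algebra $\cM$ with a tracial conditional expectation $E$ onto a unital central copy of $C(K)$, which is tracially complete with respect to $X=\{\mu\circ E:\mu\in\mathrm{Prob}(K)\}$. Its \emph{fibers} are the algebras $\cM_\tau$ for $\tau\in\partial_eX\cong K$. It is factorial of type II$_1$ exactly when the fibers are II$_1$ factors (see \cite[\S3.6]{CCEGSTW}).

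\begin{lemma}\label{lemma:dini}
A decreasing sequence of nonnegative continuous affine functions on $X$ which tends to $0$ at every point of $\partial_eX$ tends to $0$ uniformly.
\end{lemma}
\begin{proof}
The limit is affine and upper semicontinuous, so it attains its maximum on $\partial_eX$ and is therefore zero. Now apply Dini's theorem.
\end{proof}

\begin{lemma}\label{lemma:singular}
Suppose that $(\cM,X)$ is factorial and $T(\cM)\ne X$. Then there is $\rho\in T(\cM)$ such that for every $\e>0$ some positive contraction $c\in\cM$ satisfies $\rho(c)=1$ and $\max_{\tau\in X}\tau(c)\le\e$.
\end{lemma}
\begin{proof}
By the Krein--Milman theorem, $T(\cM)$ has an extreme point $\rho\notin X$. Let $\tau\in X$. The support $z$ of $\rho$ in $\pi_{(\tau+\rho)/2}(\cM)''$ is a minimal central projection, so $\tau(z\,\cdot)$ is a multiple of $\rho$. Factoriality forces $\tau(z)=0$. By Kaplansky's density theorem, the infimum of $\tau(b)+\rho(1-b)$ over the positive contractions $b\in\cM$ is zero. By the minimax theorem, so is the infimum of $\max_{\tau\in X}\tau(b)+\rho(1-b)$.

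Choose positive contractions $b_j$ with $\rho(b_j)\to1$ and $\tau(jb_j)\le2^{-j}\e$ for all $\tau\in X$. The positive contractions $c_k\coloneqq1-(1+\sum_{j\le k}jb_j)^{-1}$ increase, $c_0=0$, and the resolvent identity gives $\tau(c_k-c_{k-1})\le2^{-k}\e$. They thus converge in $\|\cdot\|_{2,X}$ to a positive contraction $c$ with $\tau(c)\le\e$ on $X$. Finally $c\ge1-(1+jb_j)^{-1}\ge\frac j{j+1}b_j$ for all $j$, whence $\rho(c)=1$.
\end{proof}

\subsection{Ranks}
For $a\in\cM_\tau$, let $[a]$ be the range projection of $a$ and put $\rk_\tau(a)\coloneqq\tau([a])=\tau([a^*])$. Rank is subadditive, and it does not increase under multiplication on either side. The \emph{nullity}
\[
\nu_\tau(a)\coloneqq1-\rk_\tau(a)=\inf_j\tau\bigl((1-j|a|)_+\bigr)
\]
is jointly upper semicontinuous on $X\times(\cM,\|\cdot\|)$.

\begin{lemma}\label{lemma:rank}
Let $a,b\in\cM$.
\begin{enumerate}
\item\label{r:schur} $\rk_\tau(a)+\rk_\tau(b-bab)=\rk_\tau(b)+\rk_\tau(a-aba)$ for all $\tau\in X$.
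\item\label{r:lower} If $\|a\|\le1$, then $\rk_\tau(b)\ge\|a\|_{2,\tau}^2-\|a-b\|_{2,\tau}^2$ for all $\tau\in X$.
\item\label{r:cut} For every $t>0$ there is $b'\in\cM$ with $\|b'\|\le t$ and $\rk_\tau(b-b')\le t^{-2}\|b\|_{2,\tau}^2$ for all $\tau\in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Elementary row and column operations turn $\left(\begin{smallmatrix}a&ab\\ba&b\end{smallmatrix}\right)$ into $a\oplus(b-bab)$, and also into $(a-aba)\oplus b$. This gives \eqref{r:schur}. If $p$ is the kernel projection of $b$ in $\cM_\tau$, then $\|a\|_{2,\tau}^2=\|(a-b)p\|_{2,\tau}^2+\|a(1-p)\|_{2,\tau}^2$, which gives \eqref{r:lower}. For \eqref{r:cut}, take $b'=bf(|b|)$ with $f(u)=t/\max\{u,t\}$.
\end{proof}

\subsection{Order zero maps}
Order zero maps are understood to be completely positive and contractive. Let $\phi\colon M_L\to\cM$ be such a map, put $h=\phi(1)$, and let $e_{i,j}$ be the images of the matrix units. By \cite{WZ}, $h$ commutes with the $e_{i,j}$ and
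\begin{equation}\label{eq:oz}
e_{i,j}e_{k,l}=\delta_{jk}\,h\,e_{i,l}.
\end{equation}
In particular $\rk_\tau(e_{1,1})\le1/L$ and $\tau(e_{1,1}^2)=\tau(h^2)/L$. For continuous $f\colon[0,1]\to[0,1]$ with $f(0)=0$, functional calculus gives an order zero map $f(\phi)$ with $f(\phi)(1)=f(h)$.

Order zero maps on $M_L$ lift along surjective $^\ast$-homomorphisms, because the cone over $M_L$ is projective \cite{Loring}. Moreover $\ell^\infty(\cM)$ surjects onto the tracial ultrapower of $\cM_\tau$. It follows that every $^\ast$-homomorphism $M_L\to\cM_\tau$ is a pointwise $\|\cdot\|_{2,\tau}$-limit of order zero maps $M_L\to\cM$.

\subsection{Regularity}
The results below are needed only to pass from Theorem \ref{thm:dichotomy} to Corollary \ref{cor:amenable}, and for the implication from \eqref{d:reg} to \eqref{d:dix}. We refer to \cite{CCEGSTW} for the definitions of property $\Gamma$ and amenability. The latter holds for tracial completions of nuclear $C^\ast$-algebras and for separable $W^\ast$-bundles with fibers $\cR$.

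\begin{theorem}\label{thm:known}
Let $(\cM,X)$ be a type II$_1$ factorial tracially complete $C^\ast$-algebra.
\begin{enumerate}[label=(\alph*)]
\item\label{k:gamma} If it has property $\Gamma$, then it is regular \cite{CCEGSTW,ET}.
\item\label{k:amen} If it is $\|\cdot\|_{2,X}$-separable, amenable and regular, then it has property $\Gamma$ \cite{EHSSTW}.
\item\label{k:dix} If it is a regular $W^\ast$-bundle, then it has the Dixmier property \cite[Theorem F]{JRW}.
\item\label{k:oz} If it is a $\|\cdot\|_{2,X}$-separable $W^\ast$-bundle with all fibers $\cR$, then it is trivial if and only if it has property $\Gamma$ \cite[Theorem 15]{Ozawa}.
\end{enumerate}
\end{theorem}

\section{Infinite Quotients and Comparison of Projections}\label{S.3}

This section contains the proof of Theorem \ref{thm:dichotomy}. Throughout, $(\cM,X)$ is a type II$_1$ factorial tracially complete $C^\ast$-algebra. For $v=(v_1,v_2)\in\cM_1\times\cM_1$ set
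\[
\Delta(v)\coloneqq\sum_{i,j=1}^2|v_i^*v_j-\delta_{ij}|^2,
\]
so that $0\le\Delta(v)\le4$. Isometries in a quotient lift to contractions. Hence $\cM$ has no properly infinite quotient exactly when every $\Delta(v)$ is full, and likewise for $\cM^\omega$.

We first show that fullness yields a bounded number of elements which fill up the unit while avoiding a given element of small rank.

\begin{lemma}\label{lemma:room}
Suppose that $\cM$ or $\cM^\omega$ has no properly infinite quotient. Then there are $n\in\bbN$ and $\delta>0$ with the following property. Let $x_1,x_2,s\in\cM$ satisfy
\[
x_1x_1^*=x_2x_2^*=s,\qquad x_1x_2^*=0,\qquad\sup_{\tau\in X}\rk_\tau(s)\le\delta.
\]
Then for every $\e>0$ there are $a_1,\dots,a_n\in\cM$ of norm at most $2n$ such that $\|a_k^*sa_k\|<\e$ for all $k$ and $\|1-\sum_ka_k^*a_k\|_{2,X}<\e$.
\end{lemma}
\begin{proof}
Let $Z_n$ be the set of $v\in\cM_1\times\cM_1$ such that
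\[
\inf\Bigl\{\bigl\|1-\textstyle\sum_{k=1}^nb_k^*\Delta(v)b_k\bigr\|_{2,X}:b_k\in\cM,\ \|b_k\|\le n\Bigr\}=0.
\]
Each $Z_n$ is $\|\cdot\|_{2,X}$-closed. Under either hypothesis every $\Delta(v)$ is full in $\cM^\omega$, so the sets $Z_n$ cover the complete metric space $\cM_1\times\cM_1$. By the Baire category theorem, there are $n$, $\delta>0$ and $v^0\in\cM_1\times\cM_1$ such that $Z_n$ contains every pair of contractions $v$ with $\max_i\|v_i-v_i^0\|_{2,X}\le4\sqrt\delta$.

Let $x_1,x_2,s$ be as in the statement and let $\gamma>0$. Choose continuous functions $f,g,c$ on $[0,\infty)$ as follows.
\begin{itemize}
\item $0\le f\le1$, $f(0)=0$, and $f=1$ on $[\gamma/2,\infty)$.
\item $g=0$ on $[0,\gamma/2]$, and $0\le g(t)\le t^{-1/2}$, with $g(t)=t^{-1/2}$ for $t\ge\gamma$.
\item $0\le c\le1$, $c=0$ on $[0,\gamma]$, and $c=1$ on $[2\gamma,\infty)$.
\end{itemize}
Put $w_i\coloneqq x_i^*g(s)$ and $r\coloneqq f(x_1^*x_1)+f(x_2^*x_2)$. These are contractions, and
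\[
w_i^*w_j=\delta_{ij}\,s\,g(s)^2,\qquad rw_i=w_i=w_if(s).
\]
Let $u_i\coloneqq(1-r)v_i^0(1-f(s))$ and $v_i\coloneqq w_i+u_i$. As $w_i^*u_j=0=u_jw_i^*$ for all $i,j$, the $v_i$ are contractions. The ranks of $w_i$, $r$ and $f(s)$ are at most $\delta$, $2\delta$ and $\delta$ respectively. Thus $\|v_i-v_i^0\|_{2,X}\le4\sqrt\delta$, and $v\in Z_n$.

Since $u_jc(s)=0$, we have $v_i^*v_jc(s)=\delta_{ij}c(s)$, and hence $\Delta(v)c(s)=0$. Take $b_1,\dots,b_n$ witnessing $v\in Z_n$ to within $\e$, and set $a_k\coloneqq\Delta(v)^{1/2}b_k$. Then $\|a_k\|\le2n$ and $c(s)a_k=0$, so that
\[
\|a_k^*sa_k\|=\|a_k^*s(1-c(s))a_k\|\le8n^2\gamma.
\]
This is less than $\e$ if $\gamma$ was chosen small enough.
\end{proof}

Since $n$ is fixed, the elements $a_1,\dots,a_n$ can be stored in a small off-diagonal block of a large matrix algebra. The resulting perturbation, however small in norm, guarantees a definite amount of rank.

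\begin{lemma}\label{lemma:gp}
Let $n,\delta$ be as in the conclusion of Lemma \ref{lemma:room}, and let $L,m\in\bbN$ satisfy
\begin{equation}\label{eq:Lm}
L\ge\max\{2n,\,n/\delta,\,2m\},\qquad m^2\ge nL.
\end{equation}
Let $\phi\colon M_L\to\cM$ be an order zero map, $h\coloneqq\phi(1)$ and $e\coloneqq\sum_{i\le2m}e_{i,i}$. For all $b\in\cM$ and $\e>0$ there is a self-adjoint $w\in\cM$ such that $\|w\|<\e$, $ewe=hwh$, and
\[
m\rk_\tau(b+w)\ge\frac1L-\e-(2n+1)\rk_\tau(1-h),\qquad\tau\in X.
\]
\end{lemma}
\begin{proof}
Fix an injection $(k,l)\mapsto(i_{kl},j_{kl})$ of $\{1,\dots,n\}\times\{1,\dots,L\}$ into $\{1,\dots,m\}\times\{m+1,\dots,2m\}$. For $k\le n$ and $r\le L$ define
\[
\Theta_{k,r}(c)\coloneqq\sum_{l=1}^Le_{l,i_{kl}}\,c\,e_{j_{kl},r},\qquad c\in\cM.
\]
Put $y_k\coloneqq\Theta_{k,1}(b)$ and
\[
s\coloneqq\sum_ky_ky_k^*,\qquad x_1\coloneqq\sum_k\Theta_{k,k}(b),\qquad x_2\coloneqq\sum_k\Theta_{k,n+k}(b).
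\]
By \eqref{eq:oz} we have $\Theta_{k,r}(b)\Theta_{k',r'}(b)^*=\delta_{rr'}y_ky_{k'}^*$, so $x_1x_1^*=x_2x_2^*=s$ and $x_1x_2^*=0$. Moreover $[y_k^*]\le[e_{1,1}]$, so $\rk_\tau(s)\le n/L\le\delta$.

Fix $t>0$ with $4n^2Lt<\e$. Note that $\|a^*y_k\|^2\le\|a^*sa\|$ for all $a\in\cM$. Lemma \ref{lemma:room}, applied with a small enough tolerance, therefore gives $a_1,\dots,a_n$ of norm at most $2n$ such that
\[
d\coloneqq t^{-1}\sum_ka_k^*(y_k+ta_ke_{1,1})
\]
satisfies $\|d-e_{1,1}\|_{2,X}^2\le\e$. By Lemma \ref{lemma:rank}\eqref{r:lower},
\begin{equation}\label{eq:rkd}
\rk_\tau(d)\ge\frac{\tau(h^2)}L-\e\ge\frac1L-\rk_\tau(1-h)-\e.
\end{equation}

Set $w_0\coloneqq\sum_{k,l}e_{i_{kl},l}\,a_k\,e_{1,j_{kl}}$ and $w\coloneqq t(w_0+w_0^*)$. Then $\|w\|<\e$. From \eqref{eq:oz} and the injectivity of $(k,l)\mapsto(i_{kl},j_{kl})$ we get
\[
ewe=hwh,\qquad\Theta_{k,1}(w_0)=h^2a_kh\,e_{1,1},\qquad\Theta_{k,1}(w_0^*)=0.
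\]
Since $\rk_\tau(h^2a_kh-a_k)\le2\rk_\tau(1-h)$, the element $\sum_ka_k^*\Theta_{k,1}(b+w)$ differs from $td$ by an element of rank at most $2n\rk_\tau(1-h)$. It also has the form $\sum_{j=m+1}^{2m}c_j(b+w)e_{j,1}$ for some $c_j\in\cM$, so its rank is at most $m\rk_\tau(b+w)$. The conclusion follows from \eqref{eq:rkd}.
\end{proof}

Next we apply this perturbation inside the kernel of a self-adjoint element. Baire category is used to reach real rank zero also in \cite{JRW}, where the perturbations come from free probability.

\begin{proposition}\label{prop:rr0}
If $\cM$ or $\cM^\omega$ has no properly infinite quotient, then $\cM$ has real rank zero.
\end{proposition}
\begin{proof}
The function $\kappa(a)\coloneqq\max_{\tau\in X}\nu_\tau(a)$ is upper semicontinuous on the Banach space $(\cM_{sa},\|\cdot\|)$, so its points of continuity are dense. We will show that $\kappa(a)=0$ at every such point $a$.

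This suffices. Indeed, if $\kappa(a)=0$ then $\tau((1-j|a|)_+)\to0$ uniformly on $X$, by Lemma \ref{lemma:dini}. The sequence $\min\{ja_+,1\}$ is then $\|\cdot\|_{2,X}$-Cauchy, and its limit $p$ equals $\chi_{(0,\infty)}(a)$ in every $\cM_\tau$. So $a+t(2p-1)$ is self-adjoint and invertible for all $t>0$.

Suppose then that $a$ is a point of continuity and $\kappa\coloneqq\kappa(a)>0$. Take $n,\delta$ from Lemma \ref{lemma:room}, and fix $L,m$ satisfying \eqref{eq:Lm} and $2m\le\kappa L$. For instance, let $L$ be large and $m=\lceil\sqrt{nL}\rceil$. Consider the compact set $X_0\coloneqq\{\tau\in X:\nu_\tau(a)=\kappa\}$.

\begin{claim}\label{claim:local}
Every $\tau\in X_0$ has a compact neighborhood $U$ in $X$ such that the open set
\[
\Bigl\{y\in\cM_{sa}:\max_{\sigma\in U}\nu_\sigma(y)<\kappa-\frac1{2mL}\Bigr\}
\]
is norm-dense in a ball centered at $a$.
\end{claim}
\begin{proof}
Let $P\in\cM_\tau$ be the kernel projection of $a$. If $z\in\cM_\tau$ is a nonzero central projection, then $\tau(z\,\cdot)/\tau(z)\in X$, and so $\tau(zP)\le\kappa\tau(z)$. As $\tau(P)=\kappa$, the center-valued trace of $P$ is the constant $\kappa\ge2m/L$. Since $\cM_\tau$ is of type II$_1$, there is a unital $^\ast$-homomorphism $\pi\colon M_L\to\cM_\tau$ sending the first $2m$ diagonal matrix units under $P$.

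Let $\eta>0$, to be specified at the end. Pick $\gamma>0$ with $\tau(\chi_{(0,\gamma]}(|a|))<\eta$. Define positive contractions
\[
g\coloneqq(1-2|a|/\gamma)_+,\qquad q\coloneqq\min\{(2|a|/\gamma-1)_+,1\}.
\]
Then $gq=0$ and $gP=P$. Let $\psi\colon M_L\to\cM$ be an order zero map close to $\pi$ in $\|\cdot\|_{2,\tau}$, and put $\phi\coloneqq f(\psi)$ with $f(t)=\min\{2t,1\}$. Let $h$ and $e$ be associated with $\phi$ as in Lemma \ref{lemma:gp}. For all $\sigma\in X$,
\[
\rk_\sigma(1-h)\le2\sigma(1-\psi(1)),\qquad\rk_\sigma(q-q^2)\le\sigma\bigl(\chi_{[\gamma/2,\gamma]}(|a|)\bigr),
\]
and the right-hand sides are upper semicontinuous in $\sigma$. Hence, if $\psi$ is close enough to $\pi$, there is a compact neighborhood $U$ of $\tau$ such that all $\sigma\in U$ satisfy
\begin{gather*}
\rk_\sigma(1-h)<\eta,\qquad\|(1-g)e\|_{2,\sigma}^2<\eta,\\
\rk_\sigma(q-q^2)<\eta,\qquad\rk_\sigma(q)>1-\kappa-\eta.
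\end{gather*}

In the rest of the proof, $C$ denotes constants depending only on $n$. We write $b\equiv b'$ if $\rk_\sigma(b-b')\le C\eta$ for all $\sigma\in U$. This relation is preserved by multiplication by arbitrary elements of $\cM$, whatever their norms. We have $h\equiv1$, $q^2\equiv q$ and $e^2=he\equiv e$.

By Lemma \ref{lemma:rank}\eqref{r:cut} there is $b'\equiv(1-g)e$ with $\|b'\|\le1/2$. Then $(1-b')e\equiv ge$, so $d\coloneqq(1-b')^{-1}$ satisfies
\begin{equation}\label{eq:dge}
dge\equiv e.
\end{equation}

The element $qaq+i(1-q)$ is a nowhere vanishing function of $a$. Thus $T\coloneqq qa'q+i(1-q)$ is invertible for all self-adjoint $a'$ in some ball centered at $a$. Fix such an $a'$ and put
\[
R\coloneqq qT^{-1}q,\qquad S\coloneqq a'-a'Ra'.
\]
From $T(1-q)\equiv i(1-q)$ we get $qT^{-1}(1-q)\equiv0$, and therefore
\[
Ra'q=q-iqT^{-1}(1-q)\equiv q.
\]
It follows that $Ra'R\equiv R$, and that $\rk_\sigma(R)\ge1-\kappa-C\eta$ for $\sigma\in U$.

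Let $0<\e\le\eta$. Apply Lemma \ref{lemma:gp} to $b=dSd^*$ to obtain $w$, and set $y\coloneqq a'+gwg$. Then $y$ is self-adjoint and $\|y-a'\|<\e$. As $w\equiv hwh=ewe$, relation \eqref{eq:dge} gives $d(S+gwg)d^*\equiv dSd^*+w$. Hence
\[
\rk_\sigma(S+gwg)\ge\frac1{mL}-C\eta,\qquad\sigma\in U.
\]
Since $gR=Rg=0$, we have $RyR=Ra'R$ and $y-yRy=S+gwg$. Lemma \ref{lemma:rank}\eqref{r:schur} now yields, for $\sigma\in U$,
\begin{align*}
\rk_\sigma(y)&=\rk_\sigma(R)+\rk_\sigma(S+gwg)-\rk_\sigma(R-Ra'R)\\
&\ge1-\kappa+\frac1{mL}-C\eta.
\end{align*}
The claim follows on choosing $\eta$ at the outset so that $C\eta<1/(2mL)$.
\end{proof}

Cover $X_0$ by the interiors of finitely many sets $U$ from Claim \ref{claim:local}. The complement $X_1$ of these interiors is compact, and $\nu_\sigma(a)<\kappa$ on it. By upper semicontinuity there is $0<\theta\le1/(2mL)$ such that $\nu_\sigma(y)<\kappa-\theta$ for all $\sigma\in X_1$ and all $y$ close enough to $a$. A finite intersection of dense open subsets of a ball is dense, so there are $y$ arbitrarily close to $a$ with $\kappa(y)\le\kappa-\theta$. This contradicts continuity at $a$.
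\end{proof}

The remaining properties follow from real rank zero by exhaustion arguments in the spirit of Murray and von Neumann. Related statements appear in \cite{EHSSTW,Vaccaro}, and we include a proof for completeness.

\begin{proposition}\label{prop:regular}
If $\cM$ has real rank zero, then $(\cM,X)$ is regular, comparison holds in every $M_k(\cM)$, and $T(\cM)=X$.
\end{proposition}
\begin{proof}
We begin with comparison. Let $p,q\in\cM$ be projections with $\tau(p)\le\tau(q)$ on $X$.

\begin{claim}
There is a countable set $D\subseteq\cM$ such that $\tau(z(q-p))\ge0$ whenever $\tau\in X$ and $z\in\cM_\tau$ is a projection commuting with $D$.
\end{claim}
\begin{proof}
Otherwise there is $\e>0$ such that for every finite $D\subseteq\cM$ there are $\tau_D\in X$ and a projection $z_D$ commuting with $D$ with $\tau_D(z_D(q-p))\le-\e$. Let $(\tau,\sigma)$ be a weak$^*$ cluster point of the net $(\tau_D,\tau_D(z_D\,\cdot))$. Then $\sigma$ is tracial and $0\le\sigma\le\tau$, so $\sigma$ is a multiple of an element of $X$. This contradicts $\sigma(q-p)\le-\e$.
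\end{proof}

Let $N\subseteq\cM$ be a separable unital $C^\ast$-subalgebra of real rank zero containing $D$, $p$ and $q$. Let $(a_j)$ be a dense sequence in $N$ in which every term occurs infinitely often. Starting from $p_0=p$ and $q_0=q$, we construct partial isometries $v_j\in q_{j-1}Np_{j-1}$ such that $p_j\coloneqq p_{j-1}-v_j^*v_j$ and $q_j\coloneqq q_{j-1}-v_jv_j^*$ satisfy $\|q_ja_jp_j\|\le1/j$.

Put $b=q_{j-1}a_jp_{j-1}$. Approximating $b^*b$ by an element of finite spectrum, we find a projection $r\le p_{j-1}$ in $N$ such that $\|b(p_{j-1}-r)\|\le1/j$ and $rb^*br$ is invertible in $rNr$. Then $v_j\coloneqq br(rb^*br)^{-1/2}$ is as required.

Fix $\tau\in X$, and let $p_\infty,q_\infty\in\cM_\tau$ be the limits of $(p_j)$ and $(q_j)$. Then $q_\infty Np_\infty=0$, so the central support $z$ of $p_\infty$ in $\pi_\tau(N)''$ is orthogonal to $q_\infty$. As $z$ commutes with $D$ and with all $v_j$,
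\[
0\le\tau(z(q-p))=\tau(z(q_\infty-p_\infty))=-\tau(p_\infty).
\]
By Lemma \ref{lemma:dini}, $\tau(p_j)\to0$ uniformly. So $\sum_jv_j$ converges in $\|\cdot\|_{2,X}$ to some $v$ with $v^*v=p$ and $vv^*\le q$. The same argument applies to $M_k(\cM)$, which also has real rank zero.

Suppose that $T(\cM)\ne X$. By Lemma \ref{lemma:singular} and real rank zero, there are a trace $\rho$ and a projection $r$ with $\rho(r)>1/2$ and $\tau(r)<1/2$ on $X$. Then $r$ is subequivalent to $1-r$, which is absurd. Hence $T(\cM)=X$, and in particular $\cM$ has no finite-dimensional representations.

It remains to prove existence. For self-adjoint $a\in M_k(\cM)$, let $\widehat a\in\Aff(X)$ be the function $\tau\mapsto(\tau\otimes\mathrm{Tr})(a)$. Let $\mathcal G$ be the closed subgroup of $\Aff(X)$ generated by the functions $\widehat p$, for projections $p$ in matrix algebras over $\cM$.

If $p\in M_k(\cM)$ is a full projection, then $pM_k(\cM)p$ has real rank zero and no finite-dimensional representations. By \cite{ER}, every unital $C^\ast$-algebra with these two properties contains a unital copy of the Jiang--Su algebra $\cZ$. The latter has a unique trace, and a positive contraction whose distribution is Lebesgue measure \cite[Theorem 2.1]{Rordam}. Spectral projections of finite-spectrum approximants of this element show that $t\widehat p\in\mathcal G$ for $t\in[0,1]$, and hence for $t\in\bbR$. Since $1$ and $p\oplus1$ are full, the same holds for every projection $p\in\cM$. By real rank zero, $\mathcal G$ contains $\widehat a$ for all $a\in\cM_{sa}$, so $\mathcal G=\Aff(X)$.

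Let $f\colon X\to[0,1]$ be continuous and affine. For $j\ge1$ choose projections $r_j,s_j$ over $\cM$ with $f+2^{-j-1}<\widehat r_j-\widehat s_j<f+2^{-j}$. By comparison, there are projections $f_1\ge f_2\ge\cdots$ in $M_2(\cM)$ with $\widehat f_j=\widehat r_j-\widehat s_j$. They converge in $\|\cdot\|_{2,X}$ to a projection $p$ with $\widehat p=f$. By comparison again, $p$ is equivalent to a projection in $\cM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Each of \eqref{d:quot} and \eqref{d:ultra} implies \eqref{d:reg}, by Propositions \ref{prop:rr0} and \ref{prop:regular}.

Assume \eqref{d:reg}. By Proposition \ref{prop:regular}, projections in $M_k(\cM)$ with the same traces are equivalent. So $\cM$ has cancellation, which together with real rank zero gives \eqref{d:sr} (see \cite[\S6.5]{Blackadar}). Stable rank one passes to $\ell^\infty(\cM)$ and to its quotients, and it implies finiteness. Thus \eqref{d:sr} implies \eqref{d:ultra}.

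Still assuming \eqref{d:reg}, let $I$ be a closed ideal which no trace in $X$ annihilates. By compactness and real rank zero, $I$ contains a projection $p$ with $\min_{\tau\in X}\tau(p)\ge1/k$ for some $k$. Then $1$ is subequivalent to $p^{\oplus k}$, so $I=\cM$. This proves \eqref{d:ideal}. Properly infinite algebras have no traces, so \eqref{d:ideal} implies \eqref{d:quot}.

Finally, let $\cM$ be a $W^\ast$-bundle over $K$. By Theorem \ref{thm:known}\ref{k:dix}, \eqref{d:reg} implies \eqref{d:dix}. Assume \eqref{d:dix}. Since the fibers are factors, the center of $\cM$ is $C(K)$, and the only central element that can lie in the closed convex hull of the unitary orbit of $a$ is $E(a)$. Hence $E(I)\subseteq I\cap C(K)$ for every closed ideal $I$. If $I$ is proper, then $I\cap C(K)$ vanishes at a point of $K$, and the trace at that point annihilates $I$. So \eqref{d:dix} implies \eqref{d:ideal}.
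\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:amenable}]
By Theorem \ref{thm:known}\ref{k:gamma} and \ref{k:amen}, regularity and property $\Gamma$ are equivalent for the tracially complete algebras in question. Uniform property $\Gamma$ for $A$ is the same as property $\Gamma$ for its tracial completion \cite[Proposition 5.20]{CCEGSTW}. Both statements thus follow from Theorem \ref{thm:dichotomy}, using Theorem \ref{thm:known}\ref{k:oz} for the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:findim}]
Let $d$ be the dimension of the base $K$, let $v\in\cM_1\times\cM_1$, and let $\e>0$. In a fiber $\cM_\tau$, the kernel of the matrix $(v_i^*v_j)_{ij}$ has unnormalized trace at least $1$, so $\tau(\Delta(v))\ge1$. As $\Delta(v)\le4$, the projection $\chi_{[1/2,4]}(\Delta(v))$ has trace at least $1/7$. Hence $1=\sum_{k=1}^7b_k^*\Delta(v)b_k$ for some $b_k\in\cM_\tau$ of norm at most $\sqrt2$.

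By Kaplansky's theorem and continuity, every point of $K$ has a neighborhood on which this equation holds to within $\e$ in 2-norm, for suitable $b_k\in\cM$ of norm at most $\sqrt2$. Take a subordinate finite partition of unity $(f_\alpha)$ which splits into $d+1$ families of orthogonal functions, and let $b_{k,\alpha}$ be the corresponding elements. Summing $f_\alpha^{1/2}b_{k,\alpha}$ over each family gives $7(d+1)$ elements $c_l$ of norm at most $\sqrt2$ with $\|1-\sum_lc_l^*\Delta(v)c_l\|_{2,X}\le\e$.

The number and the norms of the $c_l$ are bounded independently of $v$ and $\e$. So $\Delta(v)$ is full in $\cM^\omega$ for every pair $v$ of contractions in $\cM^\omega$. We conclude by Propositions \ref{prop:rr0} and \ref{prop:regular}.
\end{proof}

\section{The Trace Problem and Expansion of Ranks}\label{S.4}

We now prove Theorem \ref{thm:trace}. The main step converts \eqref{eq:hall} into an identity which holds exactly in $\cM$, and to which a discontinuous trace can therefore be applied. For matrices, the passage from rank inequalities to such identities is Gurvits' operator scaling \cite{Gurvits,GGOW}. We use an operator monotone variant of that iteration, so that Lemma \ref{lemma:dini} makes the convergence uniform over $X$.

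\begin{lemma}\label{lemma:scaling}
Let $(\cM,X)$ be tracially complete. Suppose that a positive contraction $e$ satisfies \eqref{eq:hall} for some $\lambda>1$ and $F=\{z_1,\dots,z_k\}$, where $z_1=1$. Let $0<\mu<\lambda$. Then there are $s,t,h\in\cM_+$ and contractions $x_0,\dots,x_k\in\cM$ such that
\begin{enumerate}
\item\label{s:sum} $\sum_{i\ge1}x_ix_i^*\le1$ and $\lambda x_0^*x_0+\sum_{i\ge1}x_i^*x_i=\mu$,
\item\label{s:orth} $cx_0=0$ for every $c\in\cM$ with $ce=c$,
\item\label{s:form} $\nu_\tau(h)=0$ for all $\tau\in X$, and
\[
x_0h^{1/2}=(\mu s)^{1/2}(1-e),\qquad x_ih^{1/2}=(\mu t)^{1/2}z_i\quad(i\ge1).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $z_0\coloneqq1-e$ and $s_0=t_0\coloneqq1$, and define recursively
\begin{gather*}
h_m\coloneqq\lambda z_0s_mz_0+\sum_{i\ge1}z_i^*t_mz_i,\\
s_{m+1}\coloneqq\bigl(1+\mu z_0h_m^{-1}z_0\bigr)^{-1},\qquad t_{m+1}\coloneqq\Bigl(1+\mu\sum_{i\ge1}z_ih_m^{-1}z_i^*\Bigr)^{-1}.
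\end{gather*}
Here $h_m\ge t_m$ is invertible, because $z_1=1$. Inversion reverses the order, so by induction the sequences $(s_m)$, $(t_m)$ and $(h_m)$ are decreasing. Set
\[
x_{0,m}\coloneqq(\mu s_{m+1})^{1/2}z_0h_m^{-1/2},\qquad x_{i,m}\coloneqq(\mu t_{m+1})^{1/2}z_ih_m^{-1/2}\quad(i\ge1).
\]
Then
\begin{gather}
x_{0,m}x_{0,m}^*=1-s_{m+1},\qquad\sum_{i\ge1}x_{i,m}x_{i,m}^*=1-t_{m+1},\label{eq:rows}\\
\lambda x_{0,m}^*x_{0,m}+\sum_{i\ge1}x_{i,m}^*x_{i,m}=\mu h_m^{-1/2}h_{m+1}h_m^{-1/2}\le\mu.\label{eq:cols}
\end{gather}
In particular the $x_{i,m}$ are contractions, and the continuous affine functions
\[
f_m(\tau)\coloneqq\mu-\lambda\tau(1-s_m)-\tau(1-t_m)
\]
are nonnegative and decrease with $m$.

Fix $\tau\in\partial_eX$, and let $s,t,h\in\cM_\tau$ be the limits of the three sequences. Then $h=\lambda z_0sz_0+\sum_{i\ge1}z_i^*tz_i$. Since $h_m^{1/2}\to h^{1/2}$, we have in $\|\cdot\|_{2,\tau}$
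\begin{equation}\label{eq:limit}
x_{0,m}h^{1/2}\to(\mu s)^{1/2}z_0,\qquad x_{i,m}h^{1/2}\to(\mu t)^{1/2}z_i\quad(i\ge1).
\end{equation}

\begin{claim}
The kernel projection $p$ of $h$ in $\cM_\tau$ is zero.
\end{claim}
\begin{proof}
Let $q_0\coloneqq[z_0p]$ and $q\coloneqq[Fp]$. From $hp=0$ we get $sq_0=0$ and $tq=0$. By \eqref{eq:limit}, $q_0x_{0,m}h^{1/2}\to0$ and $qx_{i,m}h^{1/2}\to0$ for $i\ge1$. As the $x_{i,m}$ are contractions and $1-p$ is in the 2-norm closure of $h^{1/2}\cM_\tau$, the same limits hold with $1-p$ in place of $h^{1/2}$. By \eqref{eq:rows} and \eqref{eq:cols},
\begin{align*}
\lambda\tau(q_0)+\tau(q)&=\lim_m\Bigl(\lambda\|q_0x_{0,m}\|_{2,\tau}^2+\sum_{i\ge1}\|qx_{i,m}\|_{2,\tau}^2\Bigr)\\
&=\lim_m\Bigl(\lambda\|q_0x_{0,m}p\|_{2,\tau}^2+\sum_{i\ge1}\|qx_{i,m}p\|_{2,\tau}^2\Bigr)\le\mu\tau(p).
\end{align*}
Let $p'\coloneqq p\wedge\chi_{\{1\}}(e)$. Then $\tau(q_0)=\tau(p)-\tau(p')$, and $\tau(q)\ge\lambda\tau(p')$ by \eqref{eq:hall}. Hence $\lambda\tau(p)\le\mu\tau(p)$, and $p=0$.
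\end{proof}

By the claim and \eqref{eq:limit}, each sequence $(x_{i,m})_m$ converges in $\|\cdot\|_{2,\tau}$. The limits $x_i$ satisfy
\[
h^{1/2}\Bigl(\lambda x_0^*x_0+\sum_{i\ge1}x_i^*x_i\Bigr)h^{1/2}=\mu h,
\]
so the sum in parentheses is $\mu$. Applying $\tau$ and using \eqref{eq:rows}, we get $f_m(\tau)\to0$.

By Lemma \ref{lemma:dini}, $f_m\to0$ uniformly on $X$. The decreasing sequences $(s_m)$ and $(t_m)$ are therefore $\|\cdot\|_{2,X}$-Cauchy. So $s,t,h$ exist as elements of $\cM$, and \eqref{eq:limit} holds in $\|\cdot\|_{2,X}$. By the claim and Lemma \ref{lemma:dini}, $\|(1-jh^{1/2})_+\|_{2,X}\to0$ as $j\to\infty$. For every $b\in\cM$,
\[
\|b\|_{2,X}\le j\|bh^{1/2}\|_{2,X}+\|b\|\,\|(1-jh^{1/2})_+\|_{2,X}.
\]
Hence each $(x_{i,m})_m$ is $\|\cdot\|_{2,X}$-Cauchy, and its limit $x_i$ lies in $\cM$. These elements satisfy \eqref{s:sum} and \eqref{s:form}. Finally, if $ce=c$ then $cz_0=0$. This gives $c(1-s_{m+1})=0$ and $cx_{0,m}=0$ for all $m$, which proves \eqref{s:orth}.
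\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
To see that \eqref{t:trace} implies \eqref{t:all}, we use the usual F\o lner argument. Suppose that $e$ is not expanding. Let $F$ be a finite set of unitaries containing $1$, and let $\e>0$. There are $\tau\in\partial_eX$ and a projection $p\le e$ in $\cM_\tau$ with $\tau([Fp])<(1+\e)\tau(p)$. For $u\in F$, both $p$ and $upu^*$ lie under $[Fp]$, so $\tau(|p-upu^*|)\le2\e\tau(p)$. As $F$ increases and $\e\to0$, the states $\tau(p\,\cdot)/\tau(p)$ therefore cluster at a trace $\rho$ with $\rho(e)=1$. If $T(\cM)=X$, this shows that $\max_{\tau\in X}\tau(e)=1$.

Clearly \eqref{t:all} implies \eqref{t:small}. Assume \eqref{t:small}, and suppose that $T(\cM)\ne X$. By Lemma \ref{lemma:singular} there are a trace $\rho$ and a positive contraction $c_0$ with $\rho(c_0)=1$ and $\tau(c_0)\le\delta/3$ on $X$. Put $e\coloneqq\min\{2c_0,1\}$ and $c\coloneqq(2c_0-1)_+$. Then $ce=c$, $\rho(c)=1$, and $e$ is expanding.

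Add $1$ to the set $F$, and apply Lemma \ref{lemma:scaling} with $1<\mu<\lambda$. Since $cx_0=0$, we have $x_0x_0^*\le1-c$, so $\rho(x_0x_0^*)=0$. Thus
\[
\mu=\lambda\rho(x_0x_0^*)+\sum_{i\ge1}\rho(x_ix_i^*)\le1,
\]
a contradiction.
\end{proof}

\section{A Non-regular Bundle with No Unexpected Traces}\label{S.5}

Here we prove Theorem \ref{thm:example}. Let
\[
Y\coloneqq\prod_{i\ge1}S^{2^{i-1}},\qquad G\coloneqq\prod_{i\ge1}\bbZ/2,\qquad K\coloneqq Y/G=\prod_{i\ge1}\bbR P^{2^{i-1}},
\]
where $G$ acts by the antipodal map in each coordinate. Write $(\cR,\tr)$ as the infinite tensor product of copies of $M_2$. Define an action $\alpha$ of $G$ on $\cR$ by letting coordinates $2j-1$ and $2j$ act on the $j$-th factor, by conjugation by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ respectively.

Let $\cM$ be the algebra of bounded $\|\cdot\|_2$-continuous functions $a\colon Y\to\cR$ such that
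\[
a(gy)=\alpha_g(a(y)),\qquad g\in G,\ y\in Y.
\]
With $E(a)\coloneqq\tr\circ\,a$, this is a $W^\ast$-bundle over $K$.

Let $Y_J$, $G_J$, $K_J$ be the products of the first $2J$ factors of $Y$, $G$, $K$. Let $A_J\subseteq\cM$ consist of the functions which factor through $Y_J$ and take values in the product $M_{2^J}\subseteq\cR$ of the first $J$ tensor factors. As $G_J$ acts freely on $Y_J$, $A_J$ is the algebra of continuous sections of a smooth $M_{2^J}$-bundle over the closed manifold $K_J$, and
\begin{equation}\label{eq:dim}
\dim K_J=4^J-1.
\end{equation}
So the dimension grows quadratically with the matrix size. This is the threshold for property $\Gamma$ identified in \cite{Toms,KT}.

The union of the algebras $A_J$ is $\|\cdot\|_{2,X}$-dense in $\cM$. Indeed, an element $a\in\cM$ has $\|\cdot\|_2$-compact range, so it is uniformly close to its composition with the conditional expectation onto $M_{2^J}$, for $J$ large. By uniform continuity we may also freeze the coordinates beyond $2J$. Both operations preserve $G_J$-equivariance, positivity and norm bounds, so they produce the required element of $A_J$. In particular $\cM$ is $\|\cdot\|_{2,X}$-separable. Evaluation at $y$ maps $A_J$ onto $M_{2^J}$, so it identifies the fiber at $Gy$ with $\cR$.

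\begin{proof}[Proof of Theorem \ref{thm:example}]
We start with \eqref{e:scalar}, which is a Borsuk--Ulam statement of the kind studied in \cite{FH}. By density and compactness, it is enough to consider a self-adjoint $a\in A_J$.

Tensor products of Pauli matrices show that the traceless self-adjoint part of $M_{2^J}$ is the sum of all non-trivial real characters of $G_J$, each occurring once. Thus $a-E(a)$ is a section of a real vector bundle over $K_J$ whose top Stiefel--Whitney class is
\[
\prod_{i=1}^{2J}\ \prod_{\ell\in\mathrm{span}(t_1,\dots,t_{i-1})}(t_i+\ell)\ \in\ H^*(K_J;\bbZ/2)=\frac{(\bbZ/2)[t_1,\dots,t_{2J}]}{(t_i^{2^{i-1}+1}:i\le2J)}.
\]
In the lexicographic order with $t_{2J}>\dots>t_1$, the leading monomial of this product is $\prod_it_i^{2^{i-1}}$, which is not in the monomial ideal of relations. The class is therefore nonzero, and $a-E(a)$ vanishes somewhere.

The proof of \eqref{e:trace} takes three steps. Say that $z=(z_1,\dots,z_{17})\in A_J^{17}$ is \emph{$J$-good} if $z_1=1$ and
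\begin{equation}\label{eq:good}
\dim\sum_iz_i(y)V\ge2\dim V
\end{equation}
for all $y\in Y$ and all subspaces $V\subseteq\bbC^{2^J}$ with $\dim V\le2^J/4$. Such tuples of matrices are known as dimension expanders. For their existence by a dimension count see \cite{Reineke}, and for their recent use in vector bundles see \cite{QT}. Here the base is too large for a dimension count to control the small subspaces, so we treat one scale at a time.

\begin{claim}\label{claim:good}
Every $J$-good tuple is a norm limit of $(J+1)$-good tuples.
\end{claim}
\begin{proof}
Let $z$ be $J$-good and $n\coloneqq2^{J+1}$. In $M_n$ the value of $z_i$ at $y$ is $z_i(y)\oplus z_i(y)$. Given $V\subseteq\bbC^{n/2}\oplus\bbC^{n/2}$, let $V_1$ be its intersection with the first summand and $V_2$ its projection onto the second. Then $\dim V=\dim V_1+\dim V_2$ and
\[
\dim\sum_i(z_i(y)\oplus z_i(y))V\ge\dim\sum_iz_i(y)V_1+\dim\sum_iz_i(y)V_2.
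\]
So \eqref{eq:good} holds when $\dim V\le n/8$. By compactness of $Y$ and of the Grassmannians, this remains true after any sufficiently small perturbation in $A_{J+1}^{17}$.

Let $n/8<r\le n/4$. Consider the manifold of triples $(V,W,b)$, where $V,W\subseteq\bbC^n$ have dimensions $r$ and $2r-1$, and $b\in M_n^{16}$ satisfies $b_iV\subseteq W$ for all $i$. Each Grassmannian has real dimension at most $n^2/2$. So the real dimension of this manifold is smaller than that of $M_n^{16}$ by at least
\[
2\cdot16\,r(n-2r+1)-n^2>32\cdot\frac n8\cdot\frac n2-n^2=n^2>\dim K_{J+1}.
\]
The group $G_{J+1}$ acts on this manifold, and the map $(V,W,b)\mapsto b$ is equivariant.

Approximate $(z_2,\dots,z_{17})$ by a smooth section $z'$. Let $\mathcal P\subseteq A_{J+1}^{16}$ be a finite-dimensional space of smooth sections which surjects onto every fiber. The set of $u\in\mathcal P$ such that $(z'+u)(y)$ belongs to such a triple for some $y$ is a smooth image of a manifold of dimension less than $\dim\mathcal P$. It therefore has measure zero. Hence $(1,z'+u)$ is $(J+1)$-good for almost every small $u\in\mathcal P$.
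\end{proof}

Distances between tuples are measured by the maximum of the operator norms. We regard a tuple $b$ in $\cR$ as a finite set when writing $[bp]$.

\begin{claim}\label{claim:robust}
If $z$ is $J$-good, there is $\e>0$ with the following property. Let $y\in Y$, let $b\in\cR^{17}$ be within $\e$ of $z(y)$, and let $P\in M_{2^J}$ be a projection with $\tr(P)\le1/4$. Then $\tr([bp])\ge\frac32\tr(p)$ for every projection $p\in\cR$ with $p\le P$.
\end{claim}
\begin{proof}
First fix $y$ and $P$. Apply Lemma \ref{lemma:scaling} in $M_{2^J}$ to $e=P$ and the tuple $z(y)$, with $\lambda=2$ and $\mu=7/4$. The resulting matrix $h$ is invertible. Put $x_i'\coloneqq(\mu t)^{1/2}b_ih^{-1/2}$ for $i\ge1$. If $b$ is close enough to $z(y)$, then
\[
\sum_{i\ge1}x_i'x_i'^*\le\frac{11}{10},\qquad2x_0^*x_0+\sum_{i\ge1}x_i'^*x_i'\ge\frac{33}{20}.
\]
For $p\le P$, let $p'\coloneqq[h^{1/2}p]$ and $q\coloneqq[t^{1/2}[bp]]$. Then $\tr(p')=\tr(p)$ and $\tr(q)\le\tr([bp])$. Moreover $x_0p'=0$ and $qx_i'p'=x_i'p'$. Consequently
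\[
\frac{33}{20}\tr(p)\le\sum_{i\ge1}\|qx_i'p'\|_2^2\le\frac{11}{10}\tr([bp]),
\]
as required.

A projection close to $P$ has the form $uPu^*$ for a unitary $u$ close to $1$, and $[bp]=[(bu)(u^*pu)]$. So a single $\e$ works on a neighborhood of $(y,P)$, and the claim follows by compactness.
\end{proof}

Every tuple in $A_1^{17}$ starting with $1$ is vacuously $1$-good. By Claims \ref{claim:good} and \ref{claim:robust} we can choose, for $J\ge2$, $J$-good tuples $z^{(J)}$ with associated constants $\e_J$ such that
\[
\|z^{(J+1)}-z^{(J)}\|\le2^{-J}\min\{\e_2,\dots,\e_J\}.
\]
They converge to a tuple $z\in\cM^{17}$ with $\|z-z^{(J)}\|\le\e_J/2$ for all $J\ge2$.

\begin{claim}
Every positive contraction $e\in\cM$ with $\|E(e)\|<1/16$ is expanding.
\end{claim}
\begin{proof}
For $\eta>0$, let $O_\eta$ be the norm interior of the set of $a\in\GL(\cM)$ such that
\[
\tr([z(y)a(y)p])\ge\tfrac32(\tr(p)-\eta)
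\]
for all $y\in Y$ and all projections $p\le e(y)$ in $\cR$. It suffices to prove that $O_\eta$ is dense in $\GL(\cM)$. Indeed, the Baire category theorem then gives $a\in\bigcap_jO_{1/j}$, and \eqref{eq:hall} holds with $F=\{z_1a,\dots,z_{17}a\}$ and $\lambda=3/2$.

Fix $a\in\GL(\cM)$ and $0<t<1$, and set
\[
c\coloneqq\bigl(1-4\|a\|^2\,|(1-e)a^{-1}|^2\bigr)_+.
\]
We compute in the fiber at $y$, omitting $y$ from the notation. If $p\le e$, then $cap=ap$. A nonzero vector $\xi$ in the range of $[c]$ satisfies $\|(1-e)a^{-1}\xi\|<\frac12\|a^{-1}\xi\|$. Therefore $[a^{-1}c]\wedge\chi_{[0,1/2]}(e)=0$, and so $\tr([c])\le2\|E(e)\|<1/8$.

Put $c_1\coloneqq(2c-1)_+$ and $c_2\coloneqq\min\{2c,1\}$, so that $c_2c_1=c_1$ and $\|E(c_2)\|<1/8$. Approximate $c_2$ in $\|\cdot\|_{2,X}$ by a positive contraction $f_0\in A_J$, for some $J\ge2$, and let
\[
f\coloneqq(2f_0-1)_+\in A_J,\qquad b\coloneqq(1-f)c_1.
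\]
If the approximation is good enough, then $\tr([f])\le2\tr(f_0)\le1/4$ in every fiber, and $\|b\|_{2,X}^2\le t^2\eta$. By Lemma \ref{lemma:rank}\eqref{r:cut}, there is $b'\in\cM$ with $\|b'\|\le t$ such that $b-b'$ has rank at most $\eta$ in every fiber. The element $a'\coloneqq(1-b')a$ is invertible, and $\|a'-a\|\le t\|a\|$. We check that $a'\in O_\eta$.

Let $p\le e$, and let $p_0$ be the largest subprojection of $p$ annihilated by $(b-b')a$. Then $\tr(p_0)\ge\tr(p)-\eta$. Since $c_1ap_0=ap_0$, we have
\[
a'p_0=(1-b)ap_0=fap_0.
\]
So $[a'p_0]$ has the same trace as $p_0$, and it lies under $[f]\in M_{2^J}$. For all $a''$ in a norm neighborhood of $a'$, which depends neither on $y$ nor on $p$, the tuple $za''a'^{-1}$ is within $\e_J$ of $z^{(J)}$. Claim \ref{claim:robust} gives
\[
\tr([za''p])\ge\tr\bigl([za''a'^{-1}[a'p_0]]\bigr)\ge\tfrac32(\tr(p)-\eta).\qedhere
\]
\end{proof}

Item \eqref{e:trace} now follows from Theorem \ref{thm:trace}. By \eqref{e:scalar}, every projection in $\cM$ equals $0$ or $1$ in some fiber. So $\cM$ is neither regular nor trivial, and it has a properly infinite quotient by Theorem \ref{thm:dichotomy}.
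\end{proof}

\section{Concluding remarks}\label{S.6}

By Theorem \ref{thm:dichotomy}, the tracial completion of the simple nuclear $C^\ast$-algebra constructed in \cite{Toms} has a simple quotient containing $\mathcal O_\infty$ unitally, although the completion has a separating family of traces. Since a $C^\ast$-algebra with a properly infinite quotient has infinite stable rank \cite{Rieffel}, the stable rank of a type II$_1$ factorial tracially complete $C^\ast$-algebra is either $1$ or $\infty$. Our proof gives little information on the infinite quotients. For instance, we do not know whether one of them can always be taken to be purely infinite.

The bundle of Theorem \ref{thm:example} is the tracial completion of the norm closure of $\bigcup_JA_J$. That algebra is separable and nuclear, but not simple. Claim \ref{claim:good} uses both the quadratic bound \eqref{eq:dim} and the fact that the ratio of consecutive matrix sizes is bounded. The usual way of achieving simplicity, by adding a summable proportion of point evaluations, does not preserve the second feature, and we have not constructed a simple example.

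Finally, the finite set $F$ in \eqref{eq:hall} plays a role similar to that of a generating set, which suggests the following question. Does $T(\cM)=X$ hold whenever $(\cM,X)$ is factorial and has a finitely generated $\|\cdot\|_{2,X}$-dense subalgebra? We do not know the answer for the tracial completion of the full group $C^\ast$-algebra $C^\ast(\bbF_2)$.

\end{document}
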